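\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[all]{xy}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\defn}[1]{\emph{#1}}
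\let\ol\overline
\let\wt\widetilde
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\colim}{colim}

\title[Higher Galois theory of the telescopic sphere]{Torsion in Picard spectra and the higher \\ Galois theory of the telescopic sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\pi$-finite Galois extensions of the $T(n)$-local sphere are classified by a pro-space, its Galois anima. Keidar asked whether this is the classifying space of the extended Morava stabilizer group. We show that it is, at all primes and all heights. Thus, although the telescope conjecture is false, the $T(n)$-local and $K(n)$-local spheres have the same higher Galois theory. We deduce this from a theorem about arbitrary $T(n)$-local commutative rings: $K(n)$-localization does not change the space of maps from $\bZ/\ell$ to the Picard spectrum. The main ingredient is a refinement of the nilpotence theorem: for each finite $m$, there is an $\MU$-nilpotent $\bE_m$-ring that is a sequential colimit of descendable $\bE_m$-rings.
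\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Fix a prime $p$ and a height $n \ge 1$. There are two candidates for the category of spectra of pure height $n$: the category $\Sp_{K(n)}$ of $K(n)$-local spectra, and the larger category $\Sp_{T(n)}$ of telescopically local spectra. Ravenel's telescope conjecture asserted that they are equal. Burklund, Hahn, Levy, and Schlank \cite{BHLS} disproved it for all $n \ge 2$. One would now like to know which features of the first category persist in the second.

Galois theory is a natural place to look. The $K(n)$-local sphere is studied by descent from its Galois closure, the Lubin--Tate spectrum, whose Galois group is the extended Morava stabilizer group $\bG_n$. Carmeli, Schlank, and Yanovski \cite{CSY2} lifted its finite abelian extensions to $\Sp_{T(n)}$. Burklund, Clausen, and Levy have announced that the finite Galois extensions in the two categories are the same (see \cite[\S 1.3]{Keidar}). On the other hand, descent along infinite Galois extensions fails in $\Sp_{T(n)}$; this is how the telescope conjecture was disproved.

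In both categories, a Galois group can be a $\pi$-finite loop space, and not merely a finite group. Keidar \cite{Keidar} recently showed that these higher extensions are classified by a pro-space, the \defn{Galois anima}, and that for $\Sp_{K(n)}$ it is $\rB\bG_n$. His proof uses infinite Galois descent, and so does not apply to $\Sp_{T(n)}$. He asks whether the answer is nonetheless the same \cite[Question~1.13]{Keidar}. The purpose of this paper is to show that it is.

\subsection{Galois extensions}

We say that a space $A$ is \defn{admissible} if it is $\pi$-finite, its homotopy groups in degrees $\ge 2$ are $p$-groups, and they vanish in degrees $>n+1$. Let $R$ be a $T(n)$-local commutative ring spectrum, and let $LR$ be its $K(n)$-localization. We write $\Gal_A(R)$ for the space of faithful $A$-Galois extensions of $R$ (\S \ref{ss:galois}); for $A=\rB G$ these are the $G$-Galois extensions of Rognes. The Galois anima $\Pi R$ is characterized by $\Gal_A(R)=\Map(\Pi R, A)$ for admissible $A$. Here is our main result.

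\begin{theorem} \label{mainthm}
For all $p$ and $n$, the natural map
\begin{displaymath}
\rB\bG_n \simeq \Pi \bS_{K(n)} \longrightarrow \Pi \bS_{T(n)}
\end{displaymath}
is an equivalence. That is, $\Gal_A(\bS_{T(n)}) \simeq \Gal_A(\bS_{K(n)})$ for all admissible $A$.
\end{theorem}

For example, if $M$ is a finite abelian $p$-group and $1 \le j \le n+1$ then the $\rB^j M$-Galois extensions of $\bS_{T(n)}$ are classified by the continuous cohomology group $\mathrm{H}^j(\bG_n, M)$. Most of the argument applies to an arbitrary ring.

\begin{theorem} \label{mainthm2}
Let $R$ be a $T(n)$-local commutative ring, and let $A$ be a connected admissible space with fundamental group $G$.
\begin{enumerate}[(a)]
\item If $G$ is solvable then $\Gal_A(R) \to \Gal_A(LR)$ is an equivalence.
\item For any $G$, the following square is cartesian:
\begin{displaymath}
\xymatrix@C=3em{
\Gal_A(R) \ar[r] \ar[d] & \Gal_A(LR) \ar[d] \\
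\Gal_{\rB G}(R) \ar[r] & \Gal_{\rB G}(LR). }
\end{displaymath}
\end{enumerate}
\end{theorem}

Since $\bG_n$ is pro-solvable, Theorem~\ref{mainthm} follows quickly from this.

\subsection{Torsion in the Picard spectrum}

By Kummer theory, abelian Galois extensions come from maps into the Picard spectrum $\pic(R)$ of the category of $T(n)$-local $R$-modules. This spectrum is expected to be sensitive to $K(n)$-localization: the authors of \cite[\S 1.5]{BHLS} announce that the map $\pi_0 \pic(\bS_{T(n)}) \to \pi_0 \pic(\bS_{K(n)})$ has infinite kernel for $n \ge 2$. We show that the difference cannot be seen by mapping in a suitable torsion spectrum.

We say that a spectrum $N$ is \defn{negligible} if $T(i) \otimes N=0$ for $0 \le i \le n$, where $T(0)$ is the rational sphere. The Eilenberg--MacLane spectrum of any torsion group is negligible, and so is any finite $p$-local spectrum of type $>n$.

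\begin{theorem} \label{mainthm3}
Let $R$ be a $T(n)$-local commutative ring and let $N$ be a connective negligible spectrum. Then the following map is an equivalence:
\begin{displaymath}
\Map(N, \pic(R)) \to \Map(N, \pic(LR)).
\end{displaymath}
\end{theorem}

For instance, taking $N=\Sigma \bZ/p^r$, we see that $R$ and $LR$ have the same space of strict $p^r$-th roots of unity.

\subsection{Descendable approximations}

The rings $R$ and $LR$ become equivalent after tensoring with $\MU$ and a finite spectrum of type $n$. We would therefore like to descend along the unit map of $\MU$. This is not possible for modules. However, it is possible for invariants that are truncated and commute with filtered colimits, thanks to the following theorem. Recall that a $p$-local ring spectrum $Q$ is \defn{descendable} if the $p$-local sphere lies in the thick tensor ideal generated by $Q$, and \defn{$\MU$-nilpotent} if $Q$ lies in the thick tensor ideal generated by $\MU$.

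\begin{theorem} \label{mainthm4}
For each integer $m \ge 1$ there is a sequence $Q_1 \to Q_2 \to \cdots$ of descendable $p$-local $\bE_m$-rings whose colimit is $\MU$-nilpotent.
\end{theorem}

The ring $Q_i$ is obtained by freely killing a map of Adams--Novikov filtration $m+1$. Its cells are indexed by configuration spaces of points in $\bR^m$, and the filtration of their attaching maps grows faster than the dimension of these spaces. A vanishing line then gives descendability.

This count requires $m<\infty$, so we must leave the world of commutative rings. That is the reason for passing from Galois extensions to Theorem~\ref{mainthm3}. When $N$ is finite, the space $\Map(N, \pic(R))$ involves only finitely many deloopings of the Picard space, and so it makes sense for $\bE_m$-rings with $m$ large. When $N$ is also negligible, this space is truncated.

\subsection{Related work}

The case $A=\rB G$ of Theorem~\ref{mainthm} is the result announced by Burklund, Clausen, and Levy. Our argument includes a proof of it, but we claim no priority; we have not seen their proof, and do not use their result. The cases in which $A$ has higher homotopy, and Theorems~\ref{mainthm2} and~\ref{mainthm3}, are new as far as we know.

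Higher Galois extensions and orientations were developed in \cite{BCSY}. From \cite{Keidar} we use the existence of the Galois anima, its value on $\bS_{K(n)}$, and higher Kummer theory; these are stated in \S \ref{ss:galois}.

Several ideas in the proofs come from elsewhere. Descendability, and descent along descendable maps, are due to Mathew \cite{Mathew}. Playing Adams filtration against the dimension of configuration spaces is the idea behind Burklund's construction of $\bE_m$-structures on Moore spectra \cite{Burklund}. Combining a vanishing line of small slope with the thick subcategory theorem is a method of Devinatz, Hopkins, and Smith \cite{DHS, HS}. Exchanging totalizations and filtered colimits for truncated functors is a familiar device in sheaf theory; see, e.g., \cite{CM}.

\subsection{Outline}

Background on localizations and descent is collected in \S \ref{s:prelim}. We prove Theorem~\ref{mainthm4} in \S \ref{s:approx}, and apply it in \S \ref{s:pic} to obtain Theorem~\ref{mainthm3}. Galois theory first appears in \S \ref{s:galois}, where we prove Theorems~\ref{mainthm2} and~\ref{mainthm}.

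\subsection{Notation}

``Category'' means $\infty$-category, ``ring'' means ring spectrum, and ``commutative'' means $\bE_{\infty}$. The following symbols are used throughout:
\begin{description}[align=right,labelwidth=2cm,leftmargin=!]
\item [ $\bS$ ] the $p$-local sphere spectrum
\item [ $\Sp$ ] the category of $p$-local spectra
\item [ $\MU$ ] the $p$-local complex bordism spectrum
\item [ $L$ ] $K(n)$-localization
\item [ $L_n$ ] localization at $K(0) \oplus \cdots \oplus K(n)$
\item [ $L_n^f$ ] localization at $T(0) \oplus \cdots \oplus T(n)$
\item [ $\ol{Q}$ ] the fiber of the unit map $\bone \to Q$ of an algebra $Q$
\item [ $Q^{\bullet}$ ] the cosimplicial object with $Q^j=Q^{\otimes (j+1)}$
\end{description}

\section{Localizations and descent} \label{s:prelim}

\subsection{Chromatic localizations}

We use the following standard facts. The localizations $L_n^f$ and $L_n$ are smashing, and the map $\MU \otimes L_n^f \bS \to \MU \otimes L_n \bS$ is an equivalence \cite{Ravenel1, Ravenel2}. Let $V$ be a finite spectrum of type $n$. Then $V \otimes -$ is conservative on $\Sp_{T(n)}$. If $M$ is $L_n^f$-local then $V \otimes M$ is $T(n)$-local, and if $M$ is $L_n$-local then $V \otimes M$ is $K(n)$-local. Finally, for each finite $m$ one can choose $V$ to be an $\bE_m$-ring \cite{Burklund}.

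\begin{lemma} \label{lem:chromatic}
Let $R$ be a $T(n)$-local commutative ring, let $V$ be a finite $\bE_1$-ring of type $n$, and let $j \ge 0$.
\begin{enumerate}[(a)]
\item Every module over $R \otimes V^j$ in $\Sp$ is $T(n)$-local.
\item Every $T(n)$-local $LR$-module is $K(n)$-local.
\item The map $R \otimes V^j \to LR \otimes V^j$ is an $\MU$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Such a module $M$ is $L_n^f$-local, since $L_n^f$ is smashing, and it is a retract of $V \otimes M$.

(b) Such a module $M$ is $L_n$-local, and so $V \otimes M$ is $K(n)$-local. Thus $M \to LM$ is an equivalence after tensoring with $V$, and hence is an equivalence.

(c) Let $C$ be the fiber. It is $L_n^f$-local. It is $K(i)$-acyclic for $i<n$ because $V$ is, and it is $K(n)$-acyclic by the definition of $L$. Thus $L_n C=0$, and so
\begin{displaymath}
\MU \otimes C \simeq \MU \otimes L_n^f \bS \otimes C \simeq \MU \otimes L_n \bS \otimes C = 0. \qedhere
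\end{displaymath}
\end{proof}

By (b), we can regard $LR$ as a $T(n)$-local ring without changing its category of modules. We do this from now on.

\subsection{Descendable algebras} \label{ss:desc}

Let $\cC$ be a stable presentably symmetric monoidal category, and let $Q$ be an $\bE_1$-algebra in $\cC$.

\begin{definition}
An object of $\cC$ is \defn{$Q$-nilpotent} if it lies in the thick tensor ideal generated by $Q$. The algebra $Q$ is \defn{descendable} if $\bone$ is $Q$-nilpotent.
\end{definition}

\begin{lemma} \label{lem:criterion}
If the natural map $\ol{Q}^{\otimes N} \otimes Z \to Z$ is null for some $N$ then $Z$ is $Q$-nilpotent.
\end{lemma}

\begin{proof}
The object $Z$ is a retract of the cofiber of this map. The cofiber has a finite filtration with quotients $Q \otimes \ol{Q}^{\otimes j} \otimes Z$ for $0 \le j<N$.
\end{proof}

\subsection{Picard spaces} \label{ss:pic}

Let $B$ be an $\bE_r$-algebra in $\cC$, with $r \ge 2$. The category $\Mod_B(\cC)$ of left modules is $\bE_{r-1}$-monoidal, functorially in $B$ \cite[\S 5.1.2]{HA}. Its invertible objects form an $\bE_{r-1}$-group $\Pic(B, \cC)$. We write $\Pic(B)$ when $\cC=\Sp$.

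The functor $\Pic$ on $\bE_r$-rings commutes with filtered colimits. Indeed, invertible modules are compact, since the unit module is, and the category of compact modules commutes with filtered colimits of rings; see \cite[\S 2.4]{MS}.

Suppose that $Q$ is an $\bE_{r+1}$-algebra. By Dunn additivity, $Q$ is an associative algebra in the category of $\bE_r$-algebras. Thus $B \otimes Q^{\bullet}$ is a cosimplicial $\bE_r$-algebra, augmented by $B$. The next result is well-known for commutative algebras \cite[\S 3.3]{Mathew}. We include the proof to make clear that commutativity is not needed.

\begin{proposition} \label{prop:descent}
Suppose that $Q$ is descendable, or that $Q$ is dualizable and $Q \otimes -$ is conservative. Then the functor
\begin{displaymath}
\Mod_B(\cC) \to \Tot \Mod_{B \otimes Q^{\bullet}}(\cC)
\end{displaymath}
is an equivalence. Consequently, $\Pic(B, \cC) \simeq \Tot \Pic(B \otimes Q^{\bullet}, \cC)$ as $\bE_{r-1}$-groups.
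\end{proposition}

\begin{proof}
We verify the hypotheses of the descent criterion \cite[Corollary~4.7.5.3]{HA}, in its comonadic form. Write $B^j$ for the terms of the augmented cosimplicial algebra. The Beck--Chevalley condition says that, for each structure map $B^i \to B^j$ and each module $M$ over $Q \otimes B^i$, the map
\begin{displaymath}
B^j \otimes_{B^i} M \to (Q \otimes B^j) \otimes_{Q \otimes B^i} M
\end{displaymath}
is an equivalence. This is clear. The functor $Q \otimes -$ is conservative in both cases.

It remains to show that $Q \otimes -$ preserves the totalization of a cosimplicial module $M^{\bullet}$ for which $Q \otimes M^{\bullet}$ is split. If $Q$ is dualizable then it preserves all limits. Suppose that $Q$ is descendable. The objects $P$ for which the $\Tot$ tower of $P \otimes M^{\bullet}$ is pro-constant form a thick tensor ideal. It contains $Q$, and hence $\bone$. The limit of a pro-constant tower is preserved by every exact functor, so the claim follows.
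\end{proof}

\section{Descendable approximations} \label{s:approx}

\subsection{The construction} \label{ss:construction}

Fix $m \ge 1$. In this section we prove Theorem~\ref{mainthm4}. We begin by defining the rings that appear in it.

For $1 \le i \le \infty$, let $Y_i$ be the $2i$-skeleton of $\MU$ in its cell structure with even cells; thus $Y_{\infty}=\MU$. Let $F_i$ be the fiber of the inclusion $\bS \to Y_i$ of the bottom cell. Define $P_i$ by the cofiber sequence
\begin{displaymath}
F_i^{\otimes (m+1)} \to \bS \to P_i.
\end{displaymath}
We let $Q_i$ be the free $\bE_m$-ring on the pointed object $\bS \to P_i$. In other words, an $\bE_m$-map $Q_i \to B$ is the same as an extension of the unit of $B$ over $P_i$. The $Q_i$ form a sequence of $\bE_m$-rings with colimit $Q_{\infty}$.

\begin{proposition} \label{prop:nilp}
The ring $Q_{\infty}$ is $\MU$-nilpotent.
\end{proposition}

\begin{proof}
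We have $F_{\infty}=\ol{\MU}$, and the composite $\ol{\MU}^{\otimes (m+1)} \to \bS \to Q_{\infty}$ is null by construction. Tensor it with $Q_{\infty}$ and compose with multiplication. This shows that $\ol{\MU}^{\otimes (m+1)} \otimes Q_{\infty} \to Q_{\infty}$ is null, so Lemma~\ref{lem:criterion} applies.
\end{proof}

To prove Theorem~\ref{mainthm4}, it therefore suffices to establish the following.

\begin{proposition} \label{prop:descendable}
The ring $Q_i$ is descendable for $i<\infty$.
\end{proposition}

We will use one consequence of the work of Devinatz, Hopkins, and Smith on vanishing lines \cite[\S 4]{DHS}. They state it for $\mathrm{BP}$, which has the same Ext groups.

\begin{theorem} \label{thm:line}
For every $\epsilon>0$ there is a non-zero finite $p$-local spectrum $Z$ with torsion-free homology, and a constant $b$, such that
\begin{displaymath}
\Ext^{s,t}_{\MU_*\MU}(\MU_*, \MU_* Z)=0 \qquad \text{for $s>\epsilon (t-s)+b$.}
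\end{displaymath}
\end{theorem}

\subsection{Filtered spectra}

We keep track of Adams--Novikov filtration using the filtered model of \cite{GIKR}, which is closely related to synthetic spectra \cite{Pstragowski}. A \defn{filtered spectrum} is a diagram $\cdots \to M^{w+1} \to M^w \to \cdots$ in $\Sp$. These form a symmetric monoidal category under Day convolution. We write $M(a)$ for the shift defined by $M(a)^w=M^{w-a}$. For a spectrum $X$, define a filtered spectrum $\Gamma X$ by
\begin{displaymath}
(\Gamma X)^w = \Tot \big( \tau_{\ge w}(\MU^{\bullet} \otimes X) \big).
\end{displaymath}
The functor $\Gamma$ is lax symmetric monoidal. If $X$ is bounded below then $(\Gamma X)^w=X$ for $w \ll 0$.

Let $\cS$ be the category of $\Gamma \bS$-modules in filtered spectra. The \defn{realization} functor $\cS \to \Sp$ takes $M$ to $\colim_{w \to -\infty} M^w$. It is symmetric monoidal, preserves colimits, and takes $\Gamma X$ to $X$ when $X$ is bounded below.

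For integers $d$ and $e$, the \defn{cell} of \defn{dimension} $d$ and \defn{excess} $e$ is the object
\begin{displaymath}
S^{d,e} = \Sigma^d (\Gamma \bS)(d+e)
\end{displaymath}
of $\cS$. We have $[S^{d,e}, M]=\pi_d M^{d+e}$ and $\Gamma(\Sigma^d \bS)=S^{d,0}$. Dimension and excess are additive under tensor products. Note that
\begin{displaymath}
\Sigma S^{d,e} = S^{d+1,e-1}.
\end{displaymath}
We say that an object $X$ of $\cS$ is \defn{built from} a family of cells if it is the colimit of a sequence $0=X_0 \to X_1 \to \cdots$ in which each $X_{j+1}/X_j$ is a finite sum of cells from the family. If $X$ and $X'$ are built from two families then $X \otimes X'$ is built from their tensor products.

\begin{lemma} \label{lem:cells}
Let $Z$ be a finite $p$-local spectrum with torsion-free homology.
\begin{enumerate}[(a)]
\item The object $\Gamma Z$ is built from the cells $S^{d,0}$ for which $\mathrm{H}_d(Z) \ne 0$.
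\item Suppose that $Z$, $\epsilon$, and $b$ are as in Theorem~\ref{thm:line}, and that $X$ is built from cells $S^{d,e}$ with $e>\epsilon d+b$. Then every map $X \to \Gamma Z$ is null.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Give $Z$ a minimal cell structure. The Atiyah--Hirzebruch spectral sequence for $\MU_* Z$ degenerates, so the cofiber sequences relating successive skeleta are short exact on $\MU$-homology. By flatness they are short exact on $\MU^j$-homology for all $j$. They are therefore preserved by $\tau_{\ge w}(\MU^j \otimes -)$, and hence by $\Gamma$.

(b) The spectral sequence of the totalization $(\Gamma Z)^w$ has $E_2$-page
\begin{displaymath}
\Ext^{s,t}_{\MU_*\MU}(\MU_*, \MU_* Z), \qquad t \ge w,
\end{displaymath}
and this term contributes to $\pi_{t-s}$. It converges completely, since only finitely many terms are non-zero in each stem. Take $w=d+e$. The terms contributing to $\pi_d$ have $s=t-d \ge e$, so they vanish if $e>\epsilon d+b$. Thus $[S^{d,e}, \Gamma Z]=0$ for each cell of $X$. Given a map $X \to \Gamma Z$, a null-homotopy on $X_j$ therefore extends to one on $X_{j+1}$. In the limit we obtain a null-homotopy on $X$.
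\end{proof}

\subsection{Counting cells}

Fix $i<\infty$, and drop it from the notation. We repeat the construction of \S \ref{ss:construction} in $\cS$. Let $\wt{F}$ be the fiber of $\Gamma \bS \to \Gamma Y$, let $\wt{P}$ be the cofiber of $\wt{F}^{\otimes (m+1)} \to \Gamma \bS$, and let $\wt{Q}$ be the free $\bE_m$-algebra on the pointed object $\wt{P}$. Let $J$ be the fiber of the unit $\Gamma \bS \to \wt{Q}$. Since realization is symmetric monoidal and preserves colimits, it takes $\wt{Q}$ to $Q$, and takes the map $J \to \Gamma \bS$ to $\ol{Q} \to \bS$.

\begin{lemma} \label{lem:count}
There is a constant $C>0$ such that $J$ is built from cells $S^{d,e}$ with $e \ge 1$ and $d \le Ce$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cells}(a) and its proof, $\Gamma Y/\Gamma \bS=\Gamma(Y/\bS)$ is built from finitely many cells of excess~0. Thus $\wt{F}$ is built from finitely many cells of excess~1, and
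\begin{displaymath}
X = \wt{P}/\Gamma \bS = \Sigma \wt{F}^{\otimes (m+1)}
\end{displaymath}
is built from finitely many cells of excess $m$. Let $D>0$ be a bound for their dimensions.

The algebra $\wt{Q}$ has an exhaustive increasing filtration that begins with $\Gamma \bS$, and whose $a$th quotient is the extended power
\begin{displaymath}
X_a = \big( \Conf_a(\bR^m)_+ \otimes X^{\otimes a} \big)_{h\Sigma_a}.
\end{displaymath}
To see this, filter $\wt{P}$ in two steps by $\Gamma \bS \to \wt{P}$, and form the free algebra on this pointed filtered object. Passing to the associated graded is symmetric monoidal and preserves colimits, so it yields the free $\bE_m$-algebra on $X$.

For $a \ge 1$, the configuration space $\Conf_a(\bR^m)$ is equivariantly equivalent to a finite free $\Sigma_a$-complex of dimension $(m-1)(a-1)$; see \cite{BZ}. Thus $X_a$ has a finite filtration whose quotients are finite sums of the objects $\Sigma^c X^{\otimes a}$, with $0 \le c \le (m-1)(a-1)$. It follows that $X_a$ is built from finitely many cells $S^{d,e}$ with
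\begin{displaymath}
e \ge am-(m-1)(a-1) \ge a, \qquad d \le aD+(m-1)(a-1) \le a(D+m).
\end{displaymath}
The object $J$ is filtered by the $\Sigma^{-1} X_a$ with $a \ge 1$. Desuspension lowers dimension and raises excess, so we can take $C=D+m$.
\end{proof}

\subsection{Completion of the proof}

We now prove Proposition~\ref{prop:descendable}. Take $\epsilon=1/(2C)$, and let $Z$ and $b$ be as in Theorem~\ref{thm:line}. Let $z$ be the dimension of the top cell of $Z$, and choose a positive integer $N>2(\epsilon z+b)$.

By Lemmas~\ref{lem:count} and~\ref{lem:cells}(a), the object $J^{\otimes N} \otimes \Gamma Z$ is built from cells $S^{d,e}$ with $e \ge N$ and $d \le Ce+z$. For such a cell we have
\begin{displaymath}
\epsilon d+b \le \tfrac{1}{2} e+\epsilon z+b < \tfrac{1}{2} e+\tfrac{1}{2} N \le e.
\end{displaymath}
By Lemma~\ref{lem:cells}(b), the natural map $J^{\otimes N} \otimes \Gamma Z \to \Gamma Z$ is null. Its realization $\ol{Q}^{\otimes N} \otimes Z \to Z$ is thus null as well, and so $Z$ is $Q$-nilpotent by Lemma~\ref{lem:criterion}.

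The spectrum $Z$ has non-zero rational homology. By the thick subcategory theorem \cite{HS}, the thick subcategory it generates contains $\bS$. Thus $\bS$ is $Q$-nilpotent. This proves Proposition~\ref{prop:descendable}, and with it Theorem~\ref{mainthm4}. \qed

\section{Torsion in the Picard spectrum} \label{s:pic}

\subsection{Reduction to finite spectra}

In this section we prove Theorem~\ref{mainthm3}. The class of connective spectra $N$ for which its conclusion holds is closed under colimits. The next lemma therefore reduces us to the case where $N$ is finite.

\begin{lemma} \label{lem:generate}
Every connective negligible spectrum lies in the closure under colimits of the finite connective negligible spectra.
\end{lemma}

\begin{proof}
Let $C$ be negligible. We first show that every $x \in \pi_0 C$ factors through a finite connective negligible spectrum. Since $C$ is rationally trivial, it is the sum of its localizations at the various primes $\ell$, and we can treat each separately. For $\ell \ne p$, the class $x$ factors through a mod $\ell^a$ Moore spectrum, which is negligible.

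For $\ell=p$, we begin in the same way, with a Moore spectrum of type~1. Suppose that $x$ factors through a map $f \colon M \to C$, with $M$ finite and connective of type $i \le n$. Let $v$ be a $v_i$-self map of $M$ of positive degree \cite{HS}. Since $T(i) \otimes C=0$, the composite of $f$ with some power of $v$ is null. Thus $f$ extends over the cofiber of this power, which is finite and connective of type $i+1$. Continuing, we reach type $n+1$.

Now let $N$ be connective and negligible. We construct maps $N_j \to N$ whose cofiber $C_j$ is $j$-connective and negligible, starting from $N_0=0$. By the above, there is a map $\Sigma^j F \to C_j$ that is surjective on $\pi_j$, where $F$ is a sum of finite connective negligible spectra. Put $N_{j+1}=N \times_{C_j} \Sigma^j F$. Then $N_1=F$, and for $j \ge 1$ the spectrum $N_{j+1}$ is the cofiber of a map $\Sigma^{j-1} F \to N_j$. Thus each $N_j$ lies in the stated closure, and so does $N=\colim N_j$.
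\end{proof}

\subsection{A truncated invariant}

For the rest of \S \ref{s:pic}, fix a finite connective negligible spectrum $N$. By the Freudenthal suspension theorem, there is an integer $k \ge 1$ and a finite pointed $(k-1)$-connected complex $K$ such that $\Sigma^k N \simeq \Sigma^{\infty} K$. For an $\bE_{k+1}$-group $G$, put
\begin{displaymath}
\Psi(G) = \Map_*(K, \rB^k G) \simeq \Map_{\bE_k}(\Omega^k K, G).
\end{displaymath}
The first description shows that $\Psi$ preserves filtered colimits, since $K$ is finite. The second shows that it preserves limits. If $G$ is the underlying space of a connective spectrum $g$ then $\Psi(G) \simeq \Map(N, g)$, naturally in $g$.

For an $\bE_{k+2}$-ring $B$, we abbreviate $\Psi(\Pic(B))$ to $\Psi(B)$. By \S \ref{ss:pic}, this functor of $B$ preserves filtered colimits.

\begin{lemma} \label{lem:truncated}
If $B$ is $L_n^f$-local then $\Psi(B)$ is $k$-truncated.
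\end{lemma}

\begin{proof}
Since $\Pic(B)$ is an $\bE_{k+1}$-group, $\rB^k \Pic(B)$ is a loop space. Thus $\Psi(B)$ is a loop space too, and all of its components are equivalent. It therefore suffices to consider the component of the base point. We have $\Omega \Pic(B)=\GL_1(B)$, which is a union of components of $\Omega^{\infty} B$. As $K$ is connected, we find
\begin{displaymath}
\Omega^{k+1} \Psi(B) \simeq \Map_*(K, \GL_1(B)) \simeq \Map_*(K, \Omega^{\infty} B) \simeq \Map(\Sigma^k N, B).
\end{displaymath}
The last space is contractible, because $N$ is negligible and $B$ is $L_n^f$-local.
\end{proof}

The following proposition is the key step.

\begin{proposition} \label{prop:MU}
Let $B \to B'$ be a map of $L_n^f$-local $\bE_{k+2}$-rings that is an $\MU$-equivalence. Then $\Psi(B) \to \Psi(B')$ is an equivalence.
\end{proposition}

\begin{proof}
Let $Q_1 \to Q_2 \to \cdots$ be the sequence provided by Theorem~\ref{mainthm4} for $m=k+3$, and let $Q_{\infty}$ be its colimit. For $i<\infty$, Proposition~\ref{prop:descent} gives an equivalence
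\begin{displaymath}
\Psi(B) \simeq \Tot \Psi(B \otimes Q_i^{\bullet}),
\end{displaymath}
compatibly as $i$ varies. The rings $B \otimes Q_i^j$ are $L_n^f$-local, so all of the spaces $\Psi(B \otimes Q_i^j)$ are $k$-truncated by Lemma~\ref{lem:truncated}. The totalization of a cosimplicial $k$-truncated space agrees with the partial totalization $\Tot_{k+1}$. This is a finite limit, and so commutes with filtered colimits. Taking the colimit over $i$, we therefore obtain
\begin{displaymath}
\Psi(B) \simeq \Tot \colim_i \Psi(B \otimes Q_i^{\bullet}) \simeq \Tot \Psi(B \otimes Q_{\infty}^{\bullet}).
\end{displaymath}
This equivalence is natural in $B$, and holds equally for $B'$.

Let $C$ be the fiber of $B \to B'$. The spectra $X$ with $C \otimes X=0$ form a thick tensor ideal. It contains $\MU$, and hence $Q_{\infty}$. Thus $B \otimes Q_{\infty}^j \to B' \otimes Q_{\infty}^j$ is an equivalence for all $j \ge 0$, and the result follows.
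\end{proof}

\subsection{Completion of the proof}

Let $R$ be a $T(n)$-local commutative ring. Choose a finite $\bE_{k+3}$-ring $V$ of type $n$. Its image in $\Sp_{T(n)}$ is dualizable, and tensoring with it is conservative. We apply Proposition~\ref{prop:descent} to $R$ in the category $\cC=\Sp_{T(n)}$. By Lemma~\ref{lem:chromatic}(a), the modules over $R \otimes V^j$ in $\Sp_{T(n)}$ are the same as its modules in $\Sp$. We thus obtain
\begin{displaymath}
\Map(N, \pic(R)) \simeq \Psi(\Pic(R, \Sp_{T(n)})) \simeq \Tot \Psi(R \otimes V^{\bullet}),
\end{displaymath}
naturally in $R$. The same formula holds for $LR$. By Lemma~\ref{lem:chromatic}(c) and Proposition~\ref{prop:MU}, the map
\begin{displaymath}
\Psi(R \otimes V^j) \to \Psi(LR \otimes V^j)
\end{displaymath}
is an equivalence for each $j \ge 0$. This proves Theorem~\ref{mainthm3} for finite $N$, and the general case follows from Lemma~\ref{lem:generate}. \qed

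\begin{remark}
Proposition~\ref{prop:MU} and Lemma~\ref{lem:generate} also give a version of the theorem without completion. If $R$ is an $L_n^f$-local commutative ring, then $R \to L_n R$ is an $\MU$-equivalence. Thus the Picard spectra of $\Mod_R(\Sp)$ and $\Mod_{L_n R}(\Sp)$ receive the same maps from any connective negligible spectrum.
\end{remark}

\section{Galois extensions} \label{s:galois}

\subsection{Background} \label{ss:galois}

In this section, all rings are commutative and $T(n)$-local, and so are all modules and tensor products. Let $R$ be a ring and let $A$ be an admissible space. Following \cite[Definition~2.1]{Keidar}, an \defn{$A$-Galois extension} of $R$ is a functor $a \mapsto X_a$ from $A$ to commutative $R$-algebras such that:
\begin{itemize}
\item The map $R \to \lim_A X$ is an equivalence.
\item The natural map $X_a \otimes_R X_b \to (X_a)^{P(a,b)}$ is an equivalence for all $a,b \in A$, where $P(a,b)$ is the space of paths from $a$ to $b$.
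\item The functors $X_a \otimes_R -$ are jointly conservative on $R$-modules.
\end{itemize}
These form a space $\Gal_A(R)$, which is functorial in $A$ and $R$. A point $a \in A$ determines the \defn{trivial} extension $b \mapsto R^{P(a,b)}$, which is the image of the unique point of $\Gal_{\mathrm{pt}}(R)$.

Suppose that $A$ is connected, and put $S=X_a$. Then $S$ is faithful over $R$, meaning that $S \otimes_R -$ is conservative. It is also dualizable over $R$, by \cite[Proposition~6.2.1]{Rognes} and the dualizability of $\pi$-finite spaces in $\Sp_{T(n)}$ \cite{CSY1}. The second axiom says that $X$ becomes trivial over $S$.

Put $n_p=n$, and put $n_{\ell}=0$ for primes $\ell \ne p$. For each prime $\ell$, let $R[\omega_{\ell}]$ be the cyclotomic extension obtained by adjoining a primitive $\ell$th root of unity of height $n_{\ell}$. It is a faithful $(\bZ/\ell)^{\times}$-Galois extension of $R$ \cite{CSY2}. The category of modules over any $R[\omega_{\ell}]$-algebra inherits an $(\bF_{\ell}, n_{\ell})$-orientation in the sense of \cite{BCSY}. We can now state the results of Keidar that we need; they are \cite[Theorems~A, B, and~D]{Keidar}, specialized to our setting.

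\begin{theorem}[Keidar] \label{thm:keidar}
Let $R$ be a ring.
\begin{enumerate}[(a)]
\item There is a pro-object $\Pi R$ in admissible spaces such that $\Gal_A(R) \simeq \Map(\Pi R, A)$, naturally in $A$. Its $1$-truncation is the profinite groupoid classifying finite Galois extensions of $R$.
\item We have $\Pi \bS_{K(n)} \simeq \rB\bG_n$, where $\bG_n$ is the automorphism group of a pair consisting of $\ol{\bF}_p$ and a formal group of height $n$ over it.
\item If $R$ is an algebra over $\bS_{T(n)}[\omega_{\ell}]$ then the Thom construction gives an equivalence
\begin{displaymath}
\Map(\bZ/\ell, \pic(R)) \simeq \Gal_{\rB^{n_{\ell}+1} \bZ/\ell}(R).
\end{displaymath}
\end{enumerate}
\end{theorem}

The Thom construction is a colimit, so the equivalence in (c) is compatible with base change. By (a), the functor $A \mapsto \Gal_A(R)$ preserves fiber sequences. We also need descent in the variable $R$.

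\begin{lemma} \label{lem:galdesc}
Let $S$ be a faithful dualizable $R$-algebra, and form $S^{\bullet}$ using tensor products over $R$. Then $\Gal_A(R) \simeq \Tot \Gal_A(S^{\bullet})$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:descent}, applied in the category of $R$-modules, we have a symmetric monoidal equivalence $\Mod_R \simeq \Tot \Mod_{S^{\bullet}}$. Thus functors from $A$ to commutative algebras satisfy descent. The functor $S \otimes_R -$ is conservative and preserves limits, so each of the three axioms can be checked after applying it.
\end{proof}

\subsection{Abelian extensions}

It will be convenient to have a name for the property we are after.

\begin{definition}
An admissible space $A$ is \defn{good} if $\Gal_A(R) \to \Gal_A(LR)$ is an equivalence for every ring $R$.
\end{definition}

\begin{proposition} \label{prop:abelian}
The space $\rB^j \bZ/\ell$ is good for every prime $\ell$ and all $0 \le j \le n_{\ell}+1$.
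\end{proposition}

\begin{proof}
The loop space of a good space is good, so it suffices to treat $A=\rB^{n_{\ell}+1} \bZ/\ell$. Let $R$ be a ring, and put $S=R[\omega_{\ell}]$. Then $LS=(LR)[\omega_{\ell}]$, and $L(S^{\bullet})$ is the cosimplicial ring associated to $LR \to LS$. By Lemma~\ref{lem:galdesc}, it suffices to show that $\Gal_A(S^i) \to \Gal_A(L(S^i))$ is an equivalence for each $i \ge 0$. Theorem~\ref{thm:keidar}(c) identifies this map with
\begin{displaymath}
\Map(\bZ/\ell, \pic(S^i)) \to \Map(\bZ/\ell, \pic(L(S^i))).
\end{displaymath}
The spectrum $\bZ/\ell$ is connective and negligible, so this is an equivalence by Theorem~\ref{mainthm3}.
\end{proof}

Galois extensions for the two-point space are the same as idempotents. The case $j=0$ and $\ell=2$ thus gives:

\begin{corollary} \label{cor:idem}
The map $\pi_0 R \to \pi_0 LR$ is a bijection on idempotents.
\end{corollary}

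\subsection{D\'evissage}

The next lemma lets us climb a Postnikov tower. We do not analyze obstruction classes. Instead, we trivialize the part of the extension that has already been lifted, and then descend.

\begin{lemma} \label{lem:devissage}
Let $A \to A'$ be a map of admissible spaces such that $A'$ is connected and the fiber $F$ is good. Then for every ring $R$ the square
\begin{displaymath}
\xymatrix@C=3em{
\Gal_A(R) \ar[r] \ar[d] & \Gal_A(LR) \ar[d] \\
\Gal_{A'}(R) \ar[r] & \Gal_{A'}(LR) }
\end{displaymath}
is cartesian. In particular, if $A'$ is good then so is $A$.
\end{lemma}

\begin{proof}
Fix $X \in \Gal_{A'}(R)$. For an $R$-algebra $R'$, let $\Lambda(R')$ be the fiber of $\Gal_A(R') \to \Gal_{A'}(R')$ over the base change of $X$. We must show that $\Lambda(R) \to \Lambda(LR)$ is an equivalence.

Choose $a \in A'$ and put $S=X_a$. Then $S$ is faithful and dualizable over $R$. Likewise, $LS$ is faithful and dualizable over $LR$, since it is a value of the Galois extension $LX$. Applying Lemma~\ref{lem:galdesc} to both $A$ and $A'$, and taking fibers, we find
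\begin{displaymath}
\Lambda(R) \simeq \Tot \Lambda(S^{\bullet}), \qquad \Lambda(LR) \simeq \Tot \Lambda(L(S^{\bullet})).
\end{displaymath}
It thus suffices to show that $\Lambda(S^i) \to \Lambda(L(S^i))$ is an equivalence for each $i \ge 0$.

The extension $X$ becomes trivial over $S$. Since $\Gal_{(-)}(R')$ preserves fiber sequences, a trivialization gives an equivalence $\Lambda(R') \simeq \Gal_F(R')$, naturally in the $S$-algebra $R'$. Regard $S^i$ as an $S$-algebra through its first factor. The map in question is then identified with $\Gal_F(S^i) \to \Gal_F(L(S^i))$, which is an equivalence because $F$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
(a) We apply the last assertion of Lemma~\ref{lem:devissage} repeatedly, starting from Proposition~\ref{prop:abelian}. Induction on a composition series shows that $\rB G$ is good for every finite solvable group $G$. In the same way, $\rB^j M$ is good for every finite abelian $p$-group $M$ and $2 \le j \le n+1$. Now let $A$ be connected and admissible, with solvable fundamental group. The fiber of $\tau_{\le j} A \to \tau_{\le j-1} A$ is $\rB^j \pi_j(A)$, which is good. By induction on $j$, the space $A=\tau_{\le n+1} A$ is good.

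(b) The fiber of $A \to \rB G$ is the universal cover of $A$. It is good by (a), so Lemma~\ref{lem:devissage} applies.
\end{proof}

\subsection{The sphere}

We now prove Theorem~\ref{mainthm}. Put $\Pi=\Pi \bS_{T(n)}$. By Theorem~\ref{thm:keidar}(b), localization induces a map $\rB\bG_n \to \Pi$. The ring $\bS_{K(n)}$ has no non-trivial idempotents. By Corollary~\ref{cor:idem}, neither does $\bS_{T(n)}$, and so $\Pi$ is connected. Let
\begin{displaymath}
\varphi \colon \bG_n \to \pi_1(\Pi)
\end{displaymath}
be the induced homomorphism of profinite groups.

\begin{lemma} \label{lem:pi1}
The map $\varphi$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $q \colon \pi_1(\Pi) \to G$ be a finite quotient. The corresponding $G$-Galois extension $S$ of $\bS_{T(n)}$ has no non-trivial idempotents, since $q$ is surjective. By Corollary~\ref{cor:idem}, the same is true of $LS$. Since $LS$ is classified by $q \circ \varphi$, this homomorphism is surjective. As $q$ was arbitrary, $\varphi$ is surjective.

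Next, we have $\bG_n=\mathcal{O}_D^{\times} \rtimes \widehat{\bZ}$, where $\mathcal{O}_D$ is the maximal order in the central division algebra of invariant $1/n$ over $\mathbf{Q}_p$. The group $\mathcal{O}_D^{\times}$ is an extension of the cyclic group $\bF_{p^n}^{\times}$ by a pro-$p$ group. Thus every finite quotient $q \colon \bG_n \to G$ is solvable. By Theorem~\ref{mainthm2}(a), the Galois extension of $\bS_{K(n)}$ classified by $q$ lifts to $\bS_{T(n)}$. This means that $q$ factors through $\varphi$. Thus the kernel of $\varphi$ lies in every open normal subgroup, and so is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We must show that $\Gal_A(\bS_{T(n)}) \to \Gal_A(\bS_{K(n)})$ is an equivalence for every admissible $A$. Since $\Pi$ and $\rB\bG_n$ are connected, we may assume that $A$ is connected. Put $G=\pi_1(A)$. By Lemma~\ref{lem:pi1}, the map $\Gal_{\rB G}(\bS_{T(n)}) \to \Gal_{\rB G}(\bS_{K(n)})$ is an equivalence, whether or not $G$ is solvable. The result now follows from Theorem~\ref{mainthm2}(b).
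\end{proof}

\begin{remark}
The same proof shows that $\Pi LR \to \Pi R$ is an equivalence whenever $\Pi LR$ is connected with pro-solvable fundamental group. For a general ring $R$, we do not prove that finite Galois extensions of $LR$ with non-solvable group lift to $R$. By Theorem~\ref{mainthm2}(b), once the finite Galois extensions of $R$ and $LR$ are matched, the higher ones are matched too.
\end{remark}

\begin{remark}
Theorem~\ref{mainthm} does not assert that $\Sp_{T(n)}$ satisfies descent along the infinite extension with group $\bG_n$. That is false for $n \ge 2$ \cite{BHLS}. The only place where we commute a totalization with an infinite colimit is in Proposition~\ref{prop:MU}, and there the spaces involved are uniformly truncated.
\end{remark}

\end{document}
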